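\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[mathscr]{euscript}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\hfill$\square$\\}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Pee{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\HH{\mathbb H}
\newcommand\OO{\mathscr O}
\newcommand\I{\mathcal I}
\newcommand\D{\mathsf D}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathsf n}
\newcommand\To{\longrightarrow}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Crit{Crit}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\Ob{Ob}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ch{ch}

\begin{document}

\title{The singularities of moduli spaces of bundles on Calabi-Yau 3-folds}
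\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A question of Witten, studied by Thomas in \cite{T1}, asks for an $SU(4)$
bundle $E$ on a Calabi-Yau 3-fold whose cohomology pairings, or Yukawa
couplings, behave in a prescribed way. The pairings involving $H^1(\End E)$
are wanted there because they govern the deformations of $E$. Behind this
lies a general problem: which deformation spaces, and which couplings on
$H^1(\End E)$, can a stable bundle on a given Calabi-Yau 3-fold have?

One restriction is known. The moduli space is locally the critical locus of
a function, the superpotential \cite{JS}\,\cite{BBJ}. We prove that, apart
from smooth factors and the field of definition, \emph{there is no other
restriction, on any Calabi-Yau 3-fold}.

Here a Calabi-Yau 3-fold is a smooth connected complex projective 3-fold
$X$ with $K_X\cong\OO_X$ and $H^1(\OO_X)=0$. It need not be
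simply-connected. Let $k\subset\C$ be the smallest algebraically closed
field over which $X$ is defined; it contains $\overline\Q$. Following
\cite{V}, two pointed schemes have the same \emph{singularity type} if a
third pointed scheme maps smoothly to both. Their completed local rings then
become isomorphic after adjoining free variables.

\bigskip\noindent\textbf{Main Theorem.} {\it Fix a Calabi-Yau 3-fold $X$, a
polarisation, and a rank $r\ge3$. Let $f$ be any regular function on a
smooth $k$-variety, and $y$ a $k$-point of the scheme
$Y=\Crit(f)=\{df=0\}$. Then there is a rank $r$ vector bundle $E$ on $X$
such that
\begin{itemize}
\item $E$ is slope-stable and $\Lambda^rE\cong\OO_X$,
\item the moduli space of stable bundles has at $E$ the singularity type of
$(Y,y)$, and
\item if $f$ is a cubic form and $y=0$, the coupling $e\mapsto\tr(e^3)$ on
$H^1(\End E)$ is $f$, up to a linear change of coordinates and variables
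that do not appear.
\end{itemize}
The singularity type of $(Y,y)$ also occurs on the Hilbert scheme of smooth
connected curves in $X$.}
\bigskip

Conversely, moduli schemes of simple sheaves on $X$ are Zariski locally
critical loci of regular functions over $k$ (\cite{BBJ} Corollary 5.19). So
the theorem determines exactly which singularity types occur at $k$-points
of these moduli spaces, nilpotents included. For instance every Calabi-Yau
3-fold has stable $SU(3)$, $SU(4)$ and $SU(5)$ bundles whose deformation
space is $\Spec k[z]/(z^n)$ up to smooth factors, for any $n$. The same holds
for the Milnor algebra of any isolated hypersurface singularity over $k$,
whether or not it is quasi-homogeneous.

Earlier examples were computed one geometry at a time. Thomas \cite{T2}
found a stable rank 2 bundle with moduli space $\Crit(z_1^3+z_2^3)$ on a
special $(3,3)$ divisor in $\Pee^2\times\Pee^2$, and Katz \cite{K}
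calculated superpotentials of rational curves from their neighbourhoods.
Vakil \cite{V} used Mn\"ev's theorem \cite{Mn} on plane configurations to
show that moduli of stable sheaves have all singularity types defined over
$\mathbb Z$, when one is free to choose the ambient variety. That statement
is false for Calabi-Yau 3-folds. On them obstructions are dual to
deformations, so an equation cannot be added to a moduli problem without also
adding a variable, its Lagrange multiplier.

We turn this duality to our advantage. Section 1 constructs a family of
curves over $Y$ whose obstructions see every equation of $Y$. The property we
use depends only on the $K$-theory class of the family, and is supplied by a
theorem of Corti\~nas, Haesemeyer, Schlichting and Weibel. We may then add
pieces that come from smooth families without losing it, and it remains only
to get rid of the unwanted \emph{first order} deformations. Section 2 does
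this with a configuration of points and lines, in the manner of Mn\"ev and
Vakil, and Section 3 copies the configuration into a nodal curve in $X$. The
conditions imposed are transverse, so their Lagrange multipliers contribute
nothing. Section 4 converts the result into a stable bundle.

Several other ideas are borrowed. Cyclic homology is used to lift
$K$-theory classes over nonreduced bases in \cite{BEK}. Sheaves are replaced
by their syzygy bundles in \cite{JS}. Producing stability by an elementary
transformation goes back to Maruyama \cite{Ma}.

\section{$X\times\Crit(f)$}

We may take the polarisation $\OO(1)$ to be very ample. Serre duality, Hodge
symmetry and Kodaira vanishing give $H^0(T_X)=0$ and
$H^1(\OO(m))=0=H^2(\OO(m))$ for all $m$.

Since $H^0(T_X)=0$, the moduli stack of polarised 3-folds over $\Q$ is
Deligne-Mumford near $X$. Lift $X$ to a complex point of an \'etale chart.
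Then $k$ is the algebraic closure of the residue field of that point. So $k$
has finite transcendence degree, and since the tangent space of the chart is
$H^1(T_X)$, the Kodaira-Spencer map
\begin{equation}\label{KS}
\Der_\Q(k,k)\To H^1(T_X)\quad\text{is injective.}
\end{equation}
From now on we work over $k$. Parameter schemes are pointed and of finite
type, and are replaced by affine \'etale neighbourhoods of their base points
without comment.

Let $(S,s)$ be such a scheme, with Zariski tangent space $TS$. Write
$\widehat\OO_{S,s}$ as a power series ring modulo an ideal $I\subset\m^2$,
and set $\Ob S=(I/\m I)^*$. These two spaces are dual to $H^0$ and $H^{-1}$
of the derived fibre $\LL_S|_s$ of the cotangent complex. A smooth map is
surjective on $T$ and bijective on $\Ob$.

A \emph{family} over $S$ is a perfect complex $\mathcal P$ on $X\times S$,
for instance an $S$-flat coherent sheaf. Its fibre at $s$ is denoted by the
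plain letter $P$. The Atiyah class of $\mathcal P$ relative to $X$ has
components
$$
\kappa:TS\to\Ext^1(P,P),\qquad o:\Ob S\to\Ext^2(P,P).
$$
Here $\kappa$ is the Kodaira-Spencer map, and $o(\lambda)$ is the obstruction
to extending $\mathcal P$ over the thickening with ideal
$\ker\lambda\subset I$ (\cite{I} Chapter IV, \cite{HT}). Define
$$
\beta_{\mathcal P}(v,\lambda)=\tr\big(\kappa(v)\circ o(\lambda)\big)\ \in\
H^3(\OO_X)\cong k.
$$
(This is the pairing underlying the shifted symplectic form of
\cite{PTVV}.) Up to a universal sign it is a component of the Atiyah-Chern
character $\ch_2(\mathcal P)\in H^2(X\times S,\Lambda^2\LL_S)$, namely the one
in
$$
H^3(\OO_X)\otimes H^{-1}(\Lambda^2\LL_S|_s)\ \cong\ (TS\otimes\Ob S)^*.
$$
Therefore $\beta$ \emph{is additive on} $K_0(X\times S)$ (\cite{I} Chapter
V). It commutes with pull-back in $S$, so it vanishes on any family pulled
back from a smooth base. It is unchanged on twisting by a line bundle from
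$X$.

Call $\mathcal P$ \emph{complete} if $\kappa$ is onto, and
\emph{nondegenerate} if $\beta_{\mathcal P}(\,\cdot\,,\lambda)\ne0$ for every
$\lambda\ne0$. Nondegeneracy is preserved by smooth pull-back.

\begin{Lemma}\label{smooth}
Let $\mathcal E$ be a flat family of stable sheaves over $S$ which is
complete and nondegenerate. Then the map from $S$ to the moduli space is
smooth at $s$.
\end{Lemma}

\begin{Proof}
By completeness we can choose coordinates in which the map of completed local
rings is $k[[x]]/J\to k[[x,u]]/I$, with $x\mapsto x$ and with $I$ and $J$ in
the squares of the maximal ideals. Let $J'\subset I$ be the ideal generated
by $J$. If $J'\ne I$ then by Nakayama's lemma some $\lambda\ne0$ in $\Ob S$
kills $J'$. Pulling back the universal sheaf from $k[[x]]/J$ then extends
$\mathcal E$ over $k[[x,u]]/\ker\lambda$. So $o(\lambda)=0$, contradicting
nondegeneracy. Thus $I=J'$.
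\end{Proof}

Now let $f$ be a function on the smooth variety $U$, with critical point $y$.
Choose \'etale coordinates $(w,z)$ in which the Hessian at $y$ is a
nondegenerate form in $w$ alone. Restricting $f$ to the smooth subvariety
$\{\partial f/\partial w=0\}$ does not change its critical scheme near $y$.
So we may assume that the Hessian vanishes, and the ideal of $Y$ is
$I=(\partial_if)\subset\m^2$ in coordinates $z_i$. We also take $f(y)=0$.
Since $f$ is locally constant on $Y_{\mathrm{red}}$, it is nilpotent on $Y$
after shrinking.

\begin{Theorem}\label{curves}
There is a flat family $\mathcal C\subset X\times Y$ of smooth connected
curves, whose central fibre $C$ satisfies $H^1(T_X\otimes\I_C)=0$, such that
\begin{equation}\label{beta}
\beta_{\OO_{\mathcal C}}(v,\lambda)\ =\ c\,\sum_i dz_i(v)\,
\lambda(\partial_if)
\end{equation}
for a constant $c\ne0$. Since the $\partial_if$ generate $I$, the family
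$\OO_{\mathcal C}$ is nondegenerate.
\end{Theorem}

\begin{Proof}
We first find a $K$-theory class with this $\beta$. For a quasi-projective
$k$-scheme $Z$, and $F=\Q$ or $k$, put
$$
\D_F(Z)=R\Gamma\big(Z,\ [\OO_Z\to\LL_{Z/F}]\big),
$$
with $\OO_Z$ in degree 0. This is the derived de Rham complex modulo the
second step of its Hodge filtration. The next de Rham differential gives
$d:H^i(\D_F(Z))\to H^{i-1}(Z,\Lambda^2\LL_{Z/F})$.

We use the following result (\cite{CHW} Theorem 1.6, which rests on
\cite{CHSW}). For a presheaf of spectra $\mathsf E$ let $\mathsf{F_E}$ be the
homotopy fibre of the map from $\mathsf E$ to its cdh hypercohomology. On
schemes essentially of finite type over a field of characteristic zero, the
Chern character and Connes' operator induce equivalences
$$
\mathsf F_K\stackrel\sim\To\mathsf F_{HN}\stackrel\sim\longleftarrow
\mathsf F_{HC}[1],
$$
where negative cyclic homology $HN$ and cyclic homology $HC$ are taken over
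$\Q$. So if $\gamma\in HC_{-1}(Z)$ dies in cdh hypercohomology, then its image
under Connes' operator is the Chern character in $HH_0(Z)$ of a class in
$K_0(Z)$.

Under the Hodge decomposition (\cite{L} Chapter 4, \cite{W}), the weight 1
part of $HC_{-1}(Z)$ is $H^3(\D_\Q(Z))$ and the weight 2 part of $HH_0(Z)$ is
$H^2(Z,\Lambda^2\LL_{Z/\Q})$. Up to nonzero universal constants, Connes'
operator is $d$ and the weight 2 part of the Chern character is the
Atiyah-Chern character $\ch_2$. (Both characters are additive and natural,
and every bundle on $Z$ is pulled back from a product of Grassmannians, where
their agreement is classical.) Thus
\begin{equation}\label{lift}
\parbox{0.8\textwidth}{\it if $\gamma\in H^3(\D_\Q(Z))$ dies in cdh
hypercohomology, then $d\gamma$, times a nonzero constant, is $\ch_2$ of a
class in $K_0(Z)$.}
\end{equation}

Take a Koszul-Tate resolution $\OO_U[\xi_i,\ldots]$ of $\OO_Y$ with
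$\xi_i\mapsto\partial_if$. Then $f-\sum\xi_i\,dz_i$ is a cocycle in
$\D_k(Y)$. Its class $[f]\in H^0(\D_k(Y))$ is the d-critical structure of
\cite{J}, and
\begin{equation}\label{df}
d[f]=\pm\sum d\xi_i\wedge dz_i.
\end{equation}
Schemes are cdh-locally smooth, so the cdh sheafification of $\D_k$ is that of
the two-term complex $[\OO\to\Omega^1]$. Its degree 0 hypercohomology
therefore injects into $H^0_{cdh}(Y,\OO)$, where the nilpotent function $f$ is
zero. So $[f]$ dies in cdh hypercohomology.

We want to multiply $[f]$ by a generator of $H^3(\OO_X)$, allowing for the
difference between $\Q$ and $k$. The Serre dual of $H^3(\Omega^1_{X/\Q})$ is
the space of global $\Q$-derivations of $\OO_X$. It vanishes by (\ref{KS}) and
$H^0(T_X)=0$. Fix an affine cover of $X$ with \v Cech differential $\delta$, a
cocycle $\eta$ generating $H^3(\OO_X)$, and a transcendence basis
$\tau_1,\ldots,\tau_l$ of $k$. Then there are 2-cochains
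$\theta_0,\ldots,\theta_l$ of $\Omega^1_{X/\Q}$ with
$$
\delta\theta_0=d\eta,\qquad\delta\theta_j=\eta\,d\tau_j\quad(j\ge1).
$$
For a polynomial $k$-algebra $B$, the complex $[B\to\Omega^1_{B/k}]$ is
naturally quasi-isomorphic to
$$
B^{\oplus(l+1)}\To\Omega^1_{B/\Q},\qquad
(b_0,\ldots,b_l)\mapsto db_0-\sum_{j\ge1}b_j\,d\tau_j.
$$
Map this to the total \v Cech complex of $[\OO\to\Omega^1_{/\Q}]$ on
$X\times\Spec B$, whose differential is
$(u,\omega)\mapsto(\delta u,du-\delta\omega)$, by
$$
(b_0,\ldots,b_l)\mapsto\Big(b_0\eta,\ \sum_{j\ge0}b_j\theta_j\Big),
\qquad\omega\mapsto(0,\eta\,\omega).
$$
This commutes with the differentials, because
$$
d(b_0\eta)-\sum_{j\ge0}b_j\,\delta\theta_j=
\eta\,\Big(db_0-\sum_{j\ge1}b_j\,d\tau_j\Big).
$$
It is natural in $B$, so simplicial resolutions extend it to a natural map
$\mu:\D_k(S)\to\D_\Q(X\times S)[3]$ for affine $S$. Multiplying by $X$ takes
cdh covers to cdh covers, so $\mu$ passes to cdh hypercohomology. Hence
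(\ref{lift}) applies to $\gamma=\mu[f]$, giving $\alpha\in K_0(X\times Y)$.

Projecting to forms relative to $X$ kills the $\theta_j$ and turns $\mu$ into
multiplication by $\eta$. So it takes $d\gamma$ to $\pm\eta\otimes d[f]$. By
(\ref{df}), $\beta_\alpha$ has the form (\ref{beta}).

It remains to pass to curves. Any bundle on $X\times Y$ is a quotient of a sum
of copies of some $\OO(-m)$. So, modulo classes pulled back from $X$, we can
represent $\alpha$ by a vector bundle $\mathcal G$ of rank $\rho\ge2$. Since
$H^1(\OO_X)=0$ we may assume that $\det\mathcal G$ is pulled back from $X$.
For $m\gg0$, a general set of $\rho-1$ sections of $G(m)$ drops rank along a
smooth curve $C$. The sections extend over $Y$, and near $y$ they give a flat
family $\mathcal C$ with an exact sequence
\begin{equation}\label{serre}
0\to\OO(-m)^{\oplus(\rho-1)}\to\mathcal G\to\I_{\mathcal C}\otimes M\to0,
\qquad M=\det G\otimes\OO((\rho-1)m).
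\end{equation}
Hence $\beta_{\OO_{\mathcal C}}=-\beta_{\mathcal G}=-\beta_\alpha$.

For large $m$ both $H^1(T_X\otimes G\otimes M^*)$ and
$H^2(T_X\otimes M^*(-m))$ vanish, so $H^1(T_X\otimes\I_C)=0$. In the same way
$H^0(\I_C)=0=H^1(\I_C)$, so $C$ is nonempty and connected.
\end{Proof}

The family $\mathcal C$ has no reason to be complete. The next two sections
deal with the other deformations of $C$.

\section{$\Pee^2$}

Choose $m$ so large that $H^1(\OO_C(m))=0$. Three general sections of $\OO(m)$
define a map $\phi:\mathcal C\to\Pee^2$ whose restriction to $C$ has nowhere
vanishing derivative. Let $N_\phi=\phi^*T_{\Pee^2}/T_C$ be its normal line
bundle. Let $H$ be the scheme of pairs consisting of a smooth curve in $X$ and
a map from it to $\Pee^2$. Our family gives a map $h:Y\to H$.

A \emph{configuration} consists of
\begin{itemize}
\item a point of $H$,
\item finitely many points $x_a$ and lines $\ell_b$ in $\Pee^2$, which need
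not be distinct, and
\item finitely many marked points $p_\nu$, each lying on the curve or on a
specified line $\ell_b$, and each labelled by an index $a(\nu)$.
\end{itemize}
Configurations of a fixed combinatorial type form a scheme $W$, smooth over
$H$. Let $W_0\subset W$ be the subscheme where the image of each $p_\nu$ in
$\Pee^2$ is $x_{a(\nu)}$. It is cut out by two \emph{incidence equations} for
each $\nu$, and $PGL_3$ acts on it.

\begin{Theorem}\label{config}
For a suitable combinatorial type, $h$ lifts to a map $Y\to W_0$ such that at
the image of $y$ the marked points on $C$ are distinct, and
\begin{itemize}
\item[(i)] the differentials of the incidence equations are linearly
independent on $TW$,
\item[(ii)] the map $Y\times PGL_3\to W_0$ is surjective on tangent spaces.
\end{itemize}
\end{Theorem}

\begin{Proof}
We first show that finitely many points of $\Pee^2$ detect the first order
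deformations. Let $\widetilde T$ be the space of first order deformations of
the diagram $X\supset C\to\Pee^2$ in which $X$ may also vary. Since
$H^0(T_X)=0$, the kernel of $\widetilde T\to H^1(T_X)$ is $TH$. Forgetting $X$
gives a map
$$
\n:\widetilde T\To H^0(N_\phi).
$$
Its kernel comes from deformations of $X$ containing the constant deformation
of $C$. These are classified by $H^1(T_X\otimes\I_C)=0$, so $\n$ is injective.

Write $Y=\Spec R$ and let $\Delta=\Der_\Q(R,k)$ be the space of
$\Q$-derivations at $y$. (If $k=\overline\Q$ this is just $TY$.) An element
$\partial\in\Delta$ is a ring map $R\to k[\epsilon]/(\epsilon^2)$. Pulling
back $X\times Y\supset\mathcal C\to\Pee^2_\Q$ along it defines a linear map
$h_*:\Delta\to\widetilde T$ extending the derivative of $h$. The image of
$h_*\partial$ in $H^1(T_X)$ is the Kodaira-Spencer class of $\partial|_k$, so
(\ref{KS}) gives
\begin{equation}\label{vertical}
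h_*\partial\in TH\ \Longleftrightarrow\ \partial\in TY.
\end{equation}

Let $e$ be the dimension of $TH+h_*\Delta$. For general points
$p_1,\ldots,p_e\in C$, evaluating $\n$ gives an isomorphism
\begin{equation}\label{ev}
TH+h_*\Delta\ \stackrel\sim\To\ \bigoplus_iN_\phi|_{p_i}.
\end{equation}
Extend the $p_i$ to sections of $\mathcal C\to Y$; the \'etale base change
this requires does not affect $\Delta$. Let $(t_{2i-1},t_{2i})\in R^2$ be the
affine coordinates of $\phi(p_i)$.

Next we describe $\Delta$ by equations with integer coefficients. Write
$R=R_0\otimes_{k_0}k$, where $k_0\subset R_0$ are finitely generated
$\Q$-algebras, $k$ is algebraic over the fraction field of $k_0$, and
$t_1,\ldots,t_{2e}$ come from $R_0$. Then $\Delta=\Der_\Q(R_0,k)$. Extend the
$t_i$ to generators $t_1,\ldots,t_n$ of $R_0$. Among the relations between
them choose polynomials $q_j$, with integer coefficients, whose differentials
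at $t(y)\in k^n$ are a basis for the span of the differentials of all the
relations. Then
\begin{equation}\label{Delta}
\Delta=\{\dot t\in k^n:\ dq_j(\dot t)=0\ \ \forall j\}.
\end{equation}

We now encode these data by von Staudt's constructions. Begin with a frame of
four points, on which no conditions are imposed. Using $PGL_3$ we take them to
be $(0,0)$, $(1,1)$ and the points at infinity on the two axes. We may add the
line joining two distinct points, or the point where two distinct lines meet,
along with the two marked points recording this. Each such step adds four
variables and four incidence equations, and the linearised equations determine
the new variables uniquely.

These steps give the axes, the diagonal, the line at infinity, the point
$(1,0)$, and the horizontal and vertical lines through any affine point already
constructed. Using the diagonal we can pass from $(u,0)$ and $(v,0)$ to
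$(u,v)$, and back. Given also $(w,0)$, join $(0,0)$ to $(1,v)$, meet this with
the line at infinity, and join the result to $(0,w)$. This line meets the
vertical through $(u,0)$ in $(u,uv+w)$. None of these joins or meets
degenerates for any values of $u,v,w$.

Add the points $(t_i,0)$, each required only to lie on the horizontal axis.
From them we can construct the value of any polynomial in the $t_i$ with
nonnegative integer coefficients. Write $q_j=q_j^+-q_j^-$ as a difference of
two of these. Finally, require the point $(q_j^+,q_j^-)$ to lie on the
diagonal, and the point $(t_{2i-1},t_{2i})$ to be the image of the marked
point $p_i$ on the curve. Carrying out the construction over $R$ gives the
lift $Y\to W_0$.

Hold the frame fixed, and eliminate the auxiliary variables and the motions of
the marked points. The linearised incidence equations become the following
system for $(\dot t,\dot h)\in k^n\oplus TH$:
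$$
dq_j(\dot t)=0,\qquad\quad
\n(\dot h)(p_i)=(\dot t_{2i-1},\dot t_{2i})\ \text{ in }N_\phi|_{p_i}.
$$
The first equations are independent, and by (\ref{Delta}) they say that
$\dot t$ is some $\partial\in\Delta$. The others then read
$\n(\dot h-h_*\partial)(p_i)=0$. By (\ref{ev}) these are independent on
$\Delta\oplus TH$, which proves (i). Their solutions are given by
$\dot h=h_*\partial$, and then $\partial\in TY$ by (\ref{vertical}). Any
motion of the frame comes from $PGL_3$, so this proves (ii).
\end{Proof}

\section{Curves in $X$}

We now replace each point and each line of the configuration by a curve in
$X$. Put $V=H^0(\Pee^2,\OO(1))$. An \emph{auxiliary curve} is a smooth complete
intersection of two surfaces in $|\OO(d)|$. We fix $d$ so that both $d$ and the
genus $g$ of these curves are large compared with the number of marked points.

The normal bundle of an auxiliary curve is $\OO(d)^{\oplus2}$. The Koszul
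resolution and $H^1(\OO_X)=0=H^2(\OO(-d))$ show that all its first order
deformations come from deforming its two equations.

For each line $\ell_b$ choose an auxiliary curve $\Gamma_b$, with these curves
disjoint from $C$ and from each other. A general line bundle $L_b$ of degree
$g+1$ on $\Gamma_b$ has $H^1=0$ and is a base point free pencil. A general
isomorphism $H^0(\ell_b,\OO(1))\cong H^0(L_b)$ gives a map
$\phi_b:V\to H^0(L_b)$ and a cover $\Gamma_b\to\ell_b$ of degree $g+1$,
unbranched over the marked points. Lift the marked points of $\ell_b$ to
distinct points of $\Gamma_b$. All the $p_\nu$ are now distinct points of $X$.

For each point $x_a$ in turn, choose a general auxiliary curve $\Gamma_a$
through those $p_\nu$ with $a(\nu)=a$. By Bertini's theorem it meets the
curves already chosen only at these points, and with distinct tangent
directions there. A general line bundle $L_a$ of degree $g$ on $\Gamma_a$ has
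$H^1=0$ and a single section up to scale, which is nonzero at the $p_\nu$.
Choose $\phi_a:V\to H^0(L_a)$ with kernel the linear forms vanishing at $x_a$.

Together with $(C,\OO_C(m),\phi)$ we have a collection of triples
$(\Gamma_j,L_j,\phi_j)$ with $H^1(L_j)=0$. The union $\Gamma$ of the curves has
nodes $p_\nu$ and no other singularities. At each node the two maps from $V$ to
the fibres of the line bundles are onto and have the same kernel. So the $L_j$
glue to a line bundle $F$ on $\Gamma$, and the $\phi_j$ glue to a map
$$
\phi:V\otimes\OO_X\To F.
$$

Let $Q$ parametrise all nearby choices of these data, without the condition on
the kernels. Thus a point of $Q$ gives a curve near $C$, equations for the
auxiliary curves, points $p_\nu$ each lying on its two components, line
bundles $L_j$, and maps $\phi_j$. (We use relative Picard schemes and \'etale
local Poincar\'e bundles.)

These data determine a configuration, and \emph{the map $Q\to W$ is smooth}.
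To see this, make the choices in the order above. On the first curve only the
scale of $\phi$ is to be chosen. The equations of $\Gamma_b$, the bundle $L_b$
and the isomorphism with $H^0(\ell_b,\OO(1))$ are unconstrained. Lifting the
marked points is \'etale. The $p_\nu$ impose independent linear conditions on
the equations of $\Gamma_a$. Lastly $L_a$ and the scale of $\phi_a$ are
unconstrained.

Over $Q_0=Q\times_WW_0$ the gluing can be done in families. Set
$$
S=Q_0\times_{W_0}(Y\times PGL_3).
$$
Then $S$ is smooth over $Y$, and $TS\to TQ_0$ is onto by Theorem
\ref{config}(ii). On $X\times S$ we have an exact sequence of $S$-flat sheaves
\begin{equation}\label{glue}
0\to\mathcal F\to\bigoplus_j\mathcal L_j\to
\bigoplus_\nu\mathcal F|_{p_\nu}\to0
\end{equation}
and a map $\phi:V\otimes\OO\to\mathcal F$. Let $\mathcal P$ be its cone.

\begin{Theorem}\label{complex}
The family $\mathcal P$ is complete, and $\beta_{\mathcal P}$ is the pull-back
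of (\ref{beta}).
\end{Theorem}

\begin{Proof}
The sheaves in (\ref{glue}) supported on the auxiliary curves or at the nodes
are pulled back from smooth bases, as is $V\otimes\OO$. The remaining
$\mathcal L_j$ is the pull-back of $\OO_{\mathcal C}(m)$. So the statement
about $\beta$ follows from additivity. For completeness we use the Calabi-Yau
condition twice.

\begin{Lemma}\label{cone}
Let $\phi:\mathcal A\to\mathcal B$ be a map of families over a scheme $S$, such
that every first order deformation of the triple $(A,B,\phi)$ comes from $TS$.
Suppose that
$$
\Phi:\Ext^1(A,A)\oplus\Ext^1(B,B)\to\Ext^1(A,B),\qquad
(e_A,e_B)\mapsto e_B\phi-\phi e_A,
$$
is onto. Then the cone of $\phi$ is complete.
\end{Lemma}

\begin{Proof}
Represent $\phi$ by a map of bounded complexes of vector bundles, with cone
$P$ and natural maps $\iota:B\to P$ and $\pi:P\to A[1]$. Let
$\mathcal N\subset\mathcal{E}nd(P)$ be the subcomplex of endomorphisms that
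preserve $B$. Then $\HH^1(\mathcal N)$ classifies first order deformations of
the triple, and there are exact sequences
\begin{gather}
\Hom(A,B)\to\HH^1(\mathcal N)\to\Ext^1(A,A)\oplus\Ext^1(B,B),\label{triple}\\
\HH^1(\mathcal N)\to\Ext^1(P,P)\to\Ext^2(B,A).\nonumber
\end{gather}
In the second sequence the first arrow takes a deformation of the triple to
that of its cone, and the next takes $e$ to $e'=\pi e\iota$. We must show that
$e'=0$. Now $e'\phi=0=\phi e'$, so by the cyclic property of the trace $e'$
pairs to zero with the image of $\Phi$. This image is $\Ext^1(A,B)$, the Serre
dual of $\Ext^2(B,A)$.
\end{Proof}

\begin{Lemma}\label{nodes}
No first order deformation of $\Gamma$ in $X$ smooths a node.
\end{Lemma}

\begin{Proof}
Each node $p$ lies on some $\Gamma_a$. Take local coordinates with
$\Gamma=\{uv=0=w\}$ and $\Gamma_a=\{v=0=w\}$. A deformation is given near $p$
by $uv=\epsilon\sigma_1$, $w=\epsilon\sigma_2$, and we must show that
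$\sigma_1(p)=0$.

The deformation induces a section $\sigma$ of the normal bundle $N$ of
$\Gamma_a$, with at most simple poles at the nodes. Near $p$ it is
$(\sigma_1/u)\partial_v+\sigma_2\partial_w$. Since $N=\OO(d)^{\oplus2}$ there
is a regular section $\sigma'$ that equals $\partial_w$ at $p$ and vanishes at
the other nodes. Then $\sigma\wedge\sigma'$ is a section of
$\Lambda^2N\cong K_{\Gamma_a}$ which is regular away from $p$. Its residue at
$p$ is a nonzero multiple of $\sigma_1(p)$, and this vanishes by the residue
theorem.
\end{Proof}

We check the hypotheses of Lemma \ref{cone} for $A=V\otimes\OO_X$, which is
rigid, and $B=F$. A first order deformation of $F$ is locally generated by one
element, so it is a line bundle on a flat deformation of $\Gamma$. By Lemma
\ref{nodes} this curve is a union of deformations of the $\Gamma_j$, which
still meet at deformations of the $p_\nu$. Restricting to the components shows
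that any first order deformation of $(F,\phi)$ comes from $TQ_0$, and therefore
from $TS$.

Since $H^1(L_j)=0$, the sequence (\ref{glue}) gives a surjection
\begin{equation}\label{onto}
\bigoplus_\nu\Hom(V,F|_{p_\nu})\To\Ext^1(V\otimes\OO_X,F).
\end{equation}
A vector in $TQ$, together with first order deformations of the gluing
isomorphisms, defines a class $e_B\in\Ext^1(F,F)$. At each node the two
deformed maps $\phi_j$ differ by $\epsilon\psi_\nu$ for some
$\psi_\nu\in\Hom(V,F|_{p_\nu})$. The class $e_B\phi$ is the obstruction to
extending $\phi$, so up to sign it is the image of $(\psi_\nu)$ under
(\ref{onto}).

Modulo $\phi(p_\nu)$, the element $\psi_\nu$ is a tangent vector to $\Pee^2$,
namely the derivative of the $\nu$th pair of incidence equations. These
vectors can be prescribed arbitrarily, by Theorem \ref{config}(i) and the
smoothness of $Q\to W$. Rescaling the gluing at $p_\nu$ adds to $\psi_\nu$ any
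multiple of $\phi(p_\nu)$. So every collection $(\psi_\nu)$ occurs, and $\Phi$
is onto.
\end{Proof}

\section{Bundles on $X$}

Call a family \emph{good} if it is complete, its base is smooth over $Y$, and
its $\beta$ is the pull-back of (\ref{beta}) up to sign. Good families are
nondegenerate, and remain good when shifted or twisted by $\OO(m)$. Theorem
\ref{complex} provides one, which we improve by repeated use of the following.

\begin{Lemma}\label{step}
Suppose that one of the families $\mathcal A,\mathcal B$ is good, and that the
other is complete with a smooth base. If $\Ext^i(A,B)=0$ for all $i>0$, then
the cone of any $\phi:A\to B$ is the central fibre of a good family.
\end{Lemma}

\begin{Proof}
Let the bases be $S_1$ and $S_2$. By cohomology and base change, a basis of
$\Hom(A,B)$ extends to maps $\mathcal A\to\mathcal B$ near the base point of
$S_1\times S_2$. This gives a tautological map over
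$S=S_1\times S_2\times\Hom(A,B)$, where we base the last factor at $\phi$. By
(\ref{triple}), $TS\to\HH^1(\mathcal N)$ is onto. The target of $\Phi$ is zero,
so Lemma \ref{cone} shows that the cone is complete. Its base is smooth over
$Y$, and its $\beta$ is $\beta_{\mathcal B}-\beta_{\mathcal A}$.
\end{Proof}

The sheaf $F$ has homological dimension 2. So the complex $P$ of Theorem
\ref{complex} is represented by vector bundles in degrees $[-2,0]$, and its
determinant is trivial.

Suppose more generally that the central fibre $P$ of a good family is
represented by bundles in degrees $[-2,j]$, with $j\ge-1$. For $m\gg0$ there is
a map $A=\OO(-m)^{\oplus N}[-j]\to P$ which is onto on the $j$th cohomology
sheaf, and $\Ext^{>0}(A,P)=0$ by Serre vanishing. As $A$ is rigid, Lemma
\ref{step} applies. The cone is represented by bundles in degrees $[-2,j-1]$.
After two such steps and a shift we have a good family of vector bundles. By
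increasing $N$ we can make their rank $\rho$ greater than $r$.

For $m\gg0$ a general map from $\OO(-m)^{\oplus(\rho-r)}$ to the central bundle
is injective on every fibre, since the expected codimension of its degeneracy
locus is $r+1\ge4$. By Lemma \ref{step} again, the cokernel $G$ is a rank $r$
bundle lying in a good family. Its determinant is a power of $\OO(1)$.

Twisting $G$ by a large power of $\OO(1)$, we may assume that
$\det G=\OO(D)$ for a smooth connected ample surface $D$, and that
\begin{equation}\label{deg}
\deg G'<\deg G=\deg D\quad\text{for all subsheaves $G'\subset G$ of rank
$<r$.}
\end{equation}
Finally take $m\gg0$ and a general map $\psi:G\to\OO_D(m)$. It is onto because
$r>\dim D$. Define $E$ by
\begin{equation}\label{E}
0\to E\to G\stackrel\psi\To\OO_D(m)\to0.
\end{equation}

\begin{Theorem}
The sheaf $E$ of (\ref{E}) is a vector bundle with the three properties listed
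in the Main Theorem. The degeneracy locus of $r-1$ general sections of a
sufficiently positive twist of $E$ is a smooth connected curve at which the
Hilbert scheme has the singularity type of $(Y,y)$.
\end{Theorem}

\begin{Proof}
As an elementary transformation of $G$ along a divisor, $E$ is locally free,
with $\Lambda^rE\cong\det G\otimes\OO(-D)\cong\OO_X$.

For stability, consider the saturated subsheaves $G'\subset G$ with
$0<\operatorname{rank}G'<r$ and $\deg G'\ge0$. By Grothendieck's lemma
(\cite{HL} Lemma 1.7.9) they are parametrised by a scheme of finite type. Let
$n$ exceed its dimension; note that $n$ is independent of $m$. Each $G'$ is a
subbundle at the general point of $D$. For large $m$ the values of $\psi$ at
any $n$ distinct points of $D$ can be chosen freely, so $\psi|_{G'}=0$ imposes
at least $n$ linear conditions on $\psi$. Hence a general $\psi$ is nonzero on
every $G'$.

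Suppose that $E'\subset E$ has $0<\operatorname{rank}E'<r$ and $\deg E'\ge0$.
Its saturation in $G$ is one of the $G'$. Then $\psi(G')$ is a nonzero subsheaf
of $\OO_D(m)$, so has first Chern class $D$. By (\ref{deg}),
$$
\deg E'\ \le\ \deg\ker(\psi|_{G'})\ =\ \deg G'-\deg D\ <\ 0,
$$
a contradiction. So $E$ is slope-stable.

Since $H^1(\OO_X)=0=H^1(\OO_D)$, the sheaves $\OO_D(m)$ form a complete family
over the linear system $|D|$. Also $\Ext^{>0}(G,\OO_D(m))=0$. So by Lemma
\ref{step}, $E$ is the central fibre of a good family $\mathcal E$. Its base
$S$ is smooth over $Y$ by definition, and smooth over the moduli space by Lemma
\ref{smooth}. Thus the two singularity types agree.

Suppose now that $f$ is a cubic form and $y=0$, so that
$\widehat\OO_{S,s}=k[[z,u]]/(\partial_if)$. For $v\in TS$ let
$\lambda_v\in\Ob S$ evaluate the quadratic part of an equation on $v$. By
functoriality, $o(\lambda_v)$ is the obstruction to extending the deformation
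$\kappa(v)$ to second order, which is $\pm\kappa(v)^2$. So (\ref{beta}) and
Euler's identity give
$$
\tr\big(\kappa(v)^3\big)\ =\ \pm\beta_{\mathcal E}(v,\lambda_v)\ =\
\pm c\sum_iz_i(v)\,\partial_if(z(v))\ =\ \pm3c\,f(z(v)).
$$
Both $\kappa:TS\to H^1(\End E)$ and $z:TS\to TY$ are onto, and the constant is
removed by rescaling $z$. This is the third property.

The degeneracy locus $C'$ is smooth and connected, as in (\ref{serre}). By
Lemma \ref{step}, the cokernel $\I_{C'}((r-1)m')$ of
$\OO(-m')^{\oplus(r-1)}\to E$ lies in a good family for $m'\gg0$. It is torsion
free of rank 1, hence stable, so Lemma \ref{smooth} applies. Because
$H^1(\OO_X)=0$, the moduli space of ideal sheaves of curves is the Hilbert
scheme \cite{MNOP}.
\end{Proof}

The construction leaves three things open. It does not give bundles of rank 2,
and it does not remove the smooth factor. Nor does it control $c_2(E)$, so it
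says nothing about which singularities are compatible with the anomaly
condition, the last on Witten's list in \cite{T1}. The Main Theorem itself
cannot hold under that condition. By the Bogomolov inequality the condition
bounds the degree of $c_2(E)$, and stable bundles of fixed rank and determinant
obeying such a bound form a bounded family \cite{La}.

\end{document}
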